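\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\ball}{\mathsf B}
\newcommand{\dd}{\mathsf d}
\newcommand{\dimH}{\dim_{\mathcal H}}
\newcommand{\dimC}{\dim_{\mathcal C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Conformal dimension of rough differential equations]{Conformal dimension of rough differential equations driven by fractional Brownian motions}
\author{Claude}
\date{Autonomous unpublished manuscript}

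\begin{document}

\begin{abstract}
Let $X$ be a $d$-dimensional fractional Brownian motion with Hurst parameter $H\in(0,1)$, or the solution of an elliptic rough differential equation driven by one with $H>\frac14$. We prove that the graph and the range of $X$ are almost surely minimal for conformal dimension if $dH<1$, and almost surely not minimal if $dH>1$. In particular, the graph of a real fractional Brownian motion has conformal dimension $2-H$ for every $H$, and the range of Brownian motion in dimension $d\ge3$ has conformal dimension less than $2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Hausdorff dimension of a fractal depends on its metric, and it can often be lowered by a deformation that distorts shapes only by a bounded amount. The conformal dimension, introduced by Pansu \cite{Pa}, is the infimum of the dimensions that can be reached in this way. Precisely, a homeomorphism $f$ from $E\subset\R^m$ onto a metric space $(M,\dd)$ is \emph{quasisymmetric} if, for some homeomorphism $\eta$ of $[0,\infty)$,
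\[
\frac{\dd(f(x),f(y))}{\dd(f(x),f(z))}\le\eta\Big(\frac{|x-y|}{|x-z|}\Big),\qquad x,y,z\in E,\ x\ne z .
\]
One sets $\dimC E=\inf_f\dimH f(E)$, and calls $E$ \emph{minimal} if $\dimC E=\dimH E$. Deciding which sets are minimal is a basic problem of quasiconformal geometry (see \cite{MT}), and the answer is known for few random fractals.

Fractional Brownian motion and the equations it drives provide a natural family of random fractals. Let $B$ be a $d$-dimensional fractional Brownian motion with Hurst parameter $H$, and consider
\begin{equation}\label{sde}
X_t=x+\int_0^tV_0(X_s)\,ds+\sum_{i=1}^d\int_0^tV_i(X_s)\,dB^i_s,\qquad t\in[0,1],
\end{equation}
in the sense of rough paths. We write $V$ for the matrix with columns $V_1,\dots,V_d$.

The subject of this paper is the minimality of the range $X([0,1])$ and of the graph $\Gr X=\{(t,X_t):t\in[0,1]\}$. Our standing assumption and main result are as follows.

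\begin{assumption}\label{ass}
One of the following holds.
\begin{itemize}
\item[(a)] $H\in(0,1)$ and $X=B$. In this case $V$ is the identity matrix.
\item[(b)] $H\in(\frac14,1)$, the vector fields $V_0,\dots,V_d$ on $\R^d$ are smooth and bounded with all their derivatives, and $V$ is invertible with bounded inverse.
\end{itemize}
\end{assumption}

\begin{theorem}\label{main}
Under Assumption \ref{ass}, the following hold almost surely.
\begin{itemize}
\item[i.] If $dH<1$, the graph and the range are minimal, and
\[
\dimC\Gr X=1+(1-H)d,\qquad \dimC X([0,1])=d .
\]
\item[ii.] If $dH>1$, neither is minimal. Both have Hausdorff dimension $1/H$, and both have conformal dimension at most a deterministic constant $\alpha'<1/H$.
\end{itemize}
\end{theorem}

We do not treat the critical line $dH=1$, and in part ii we do not determine the value of the conformal dimension.

The closest earlier result is that of Binder, Hakobyan and Li \cite{BHL}, who proved that the graph of real Brownian motion is minimal. This is the case $d=1$, $H=\frac12$ of part i. Their proof combines Fuglede's modulus with the crossings and local times of Brownian motion. To our knowledge the minimality of the graph was open for every $H\ne\frac12$, and that of both sets was open for Brownian motion in dimension $d\ge3$. Among other random fractals, Rossi and Suomala \cite{RS} showed that fractal percolation is not minimal, and Miller and Tian \cite{MiT} showed that the Brownian sphere has conformal dimension $2$. The removability of the Brownian graph, a related question, is studied in \cite{DM,Liu}.

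The Hausdorff dimensions in Theorem \ref{main} are classical in case (a) and are due to Lou and Ouyang \cite{LO} in case (b). Our probabilistic tool comes from that paper, which builds on \cite{BNOT}. One conditions on the past and integrates by parts in the remaining noise, and the resulting conditional density takes the place of a Markov transition density. In \cite{LO} this gives two-point estimates. Here we use it, together with a bound on its gradient, to control the occupation measure over all scales. When $dH<1$ we find that the occupation measure of the graph is almost invariant under small vertical shifts. The graph then behaves like the product of a Cantor set and a cube, and such products are minimal \cite{Ty,BT}. When $dH>1$ the conditional density makes returns rare, so that the occupation measure has isolated peaks at a positive proportion of scales. We contract the metric at these peaks. The two geometric steps are deterministic, and are stated as Propositions \ref{critmin} and \ref{critdrop}.

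Section 2 collects the known facts that we use. Section 3 contains the estimates on conditional densities and occupation measures. Theorem \ref{main} is proved in Section 4.

\section{Preliminary material}

We write $|A|$ for Lebesgue measure, $\ball(x,r)$ for a closed Euclidean ball and $\|\cdot\|_q$ for the norm of $L^q(\PP)$. The completed filtration of $B$ is $(\mathcal F_s)$, and $\E_s=\E[\,\cdot\,|\mathcal F_s]$. The constants $C,c>0$ may change from line to line.

\subsection{Fractional Brownian motion and rough paths}
A two-sided fractional Brownian motion $(W_u)_{u\in\R}$ has independent centered Gaussian components with covariance
\[
R(u,v)=\tfrac12\big(|u|^{2H}+|v|^{2H}-|u-v|^{2H}\big).
\]
It is self-similar and has stationary increments. By Pitt \cite{Pi},
\begin{equation}\label{lnd}
\operatorname{Var}\big(W^1_u\,\big|\,W^1_v:|v-u|\ge r\big)\ge c\,r^{2H},\qquad 0<r\le|u|.
\end{equation}
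We use two general facts about Gaussian measures \cite{Bo}. First, the law of $W$ on $[-1,1]$ charges every uniform ball centered at $0$. Second, if $|G(W+h)-G(W)|\le L\|h\|$ for all $h$ in the Cameron--Martin space, then
\begin{equation}\label{conc}
\PP\big(G(W)\le\E G(W)-y\big)\le e^{-y^2/(2L^2)},\qquad y>0.
\end{equation}

For $H>\frac14$, the process $B$ lifts to a $\gamma$-H\"older geometric rough path for every $\gamma<H$. The Euler estimates for \eqref{sde} \cite[Chapters 10 and 15]{FV} give the next statement, which is trivial in case (a).

\begin{proposition}\label{euler}
Let $\kappa=\frac12\min\{H,1-H\}$. Almost surely, $X$ is $\gamma$-H\"older for every $\gamma<H$, and
\[
\sup_{s\ne t}\frac{|X_s-X_t-V(X_t)(B_s-B_t)|}{|s-t|^{H+\kappa}}<\infty .
\]
\end{proposition}

\subsection{Conditional Malliavin calculus}
Let $D$ be the Malliavin derivative with respect to the Wiener process in the Volterra representation of $B$. The conditional Sobolev norms are given by
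\[
\|F\|_{m,p,s}^p=\E_s|F|^p+\sum_{j=1}^m\E_s\|D^jF\|^p_{L^2([s,1]^j)} .
\]
For $F=X_t-X_s$, let $\Gamma$ be the matrix with entries $\langle DF^i,DF^j\rangle_{L^2([s,1])}$. The following estimates are from \cite[Section 5]{BNOT}, in the form given in \cite[Proposition 2.5 and Lemma 3.2]{LO}.

\begin{proposition}\label{ibp}
Assume (b) and fix $a\in(0,1)$. There is a random variable $\Theta\ge1$ with moments of all orders such that, for $a\le s<t\le1$,
\[
(t-s)^{2H}\|\Gamma^{-1}\|_{d,2^{d+2},s}+(t-s)^{-H}\|DF\|_{d,2^{d+2},s}\le(\E_s\Theta)^{2^{-d-2}}.
\]
Moreover, if $\Phi$ is smooth and bounded with all its derivatives, then
\[
\big|\E_s\,\partial_{i_1}\cdots\partial_{i_k}\Phi(X_t)\big|\le C\,\|\Phi\|_\infty\,\|\Gamma^{-1}DF\|^k_{k,2^k,s}.
\]
\end{proposition}

\section{Density and occupation estimates}

\begin{theorem}\label{density}
For every $a\in(0,1)$ there is a random variable $\Lambda$ with moments of all orders and with the following property. For $a\le s<t\le1$, the conditional law of $X_t$ given $\mathcal F_s$ almost surely has a Lipschitz density $p_{s,t}$, and
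\[
\|p_{s,t}\|_\infty\le\Lambda\,(t-s)^{-dH},\qquad \|\nabla p_{s,t}\|_\infty\le\Lambda\,(t-s)^{-(d+1)H}.
\]
\end{theorem}

\begin{proof}
In case (a) the conditional law is Gaussian, and \eqref{lnd} gives the result with $\Lambda$ constant.

In case (b), adjoin to $X$ an independent real fractional Brownian motion. The pair solves an equation of type (b) in $\R^{d+1}$, to which we apply Proposition \ref{ibp}. By the conditional H\"older inequality and the tower property,
\[
\big|\E_s\,\partial_{i_1}\cdots\partial_{i_k}\Phi(X_t)\big|\le C\,\|\Phi\|_\infty(t-s)^{-kH}\,\E_s\Theta,\qquad k\le d+1 .
\]
Given $\varphi\in C_c^\infty(\R^d)$, let $\Phi(y)$ be the integral of $\varphi$ over $\prod_i(-\infty,y_i]$. Then $\partial_1\cdots\partial_d\Phi=\varphi$ and $\|\Phi\|_\infty\le\|\varphi\|_{L^1}$. Taking $k=d$ and $k=d+1$, we bound $\E_s\varphi(X_t)$ and $\E_s\partial_i\varphi(X_t)$ in terms of $\|\varphi\|_{L^1}$. Let $\varphi$ run through a countable dense family. By duality, the conditional law and its first derivatives are bounded functions, and the stated estimates hold with $\Lambda=C\sup_s\E_s\Theta$. This variable has all moments by Doob's inequality.
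\end{proof}

\subsection{Occupation of boxes when $dH<1$}
In this subsection $dH<1$, and we put
\[
\alpha=1+(1-H)d,\qquad \mu(I\times J)=\int_I\1_J(X_t)\,dt .
\]
We use Theorem \ref{density} with $a=\frac12$. The first lemma is an instance of the Garsia--Neveu inequality.

\begin{lemma}\label{mass}
For every $q\ge1$, every interval $I\subset[\frac12,1]$ and every Borel set $J\subset\R^d$,
\[
\|\mu(I\times J)\|_q\le C_q\,|I|^{1-dH}|J| .
\]
\end{lemma}

\begin{proof}
We may assume that $q\ge2$ is an integer. Put $A=\mu(I\times J)$ and $A_u=\mu((I\cap[0,u])\times J)$. For $u\in I$, Theorem \ref{density} gives $\E_u[A-A_u]\le Z$, where $Z=C\Lambda|I|^{1-dH}|J|$. Hence
\[
\E A^q=q(q-1)\,\E\int_IA_u^{q-2}\,\E_u[A-A_u]\,\1_J(X_u)\,du\le q\,\E[ZA^{q-1}].
\]
H\"older's inequality now yields $\|A\|_q\le q\|Z\|_q$.
\end{proof}

The next lemma gains a power for the difference of two adjacent boxes. It uses the martingale decomposition familiar from stochastic sewing \cite{Le}; see \cite{CD} for related estimates for rough equations.

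\begin{lemma}\label{shift}
There is $\kappa_0>0$ with the following property. Let $I\subset[\frac12,1]$ be an interval of length $\rho$, let $J$ be a cube of side $\rho$, and let $J'$ be its translate by $\rho$ in a coordinate direction. Then, for every $q\ge1$,
\[
\|\mu(I\times J)-\mu(I\times J')\|_q\le C_q\,\rho^{\alpha+\kappa_0}.
\]
\end{lemma}

\begin{proof}
We may assume $q\ge2/(1-dH)$. Fix $\gamma\in(0,1)$ with $(d+\gamma)H<1$, and put $\varphi=\1_J-\1_{J'}$. Interpolating between the two bounds of Theorem \ref{density},
\[
|\E_s\varphi(X_t)|\le\Lambda\,\rho^{d+\gamma}(t-s)^{-(d+\gamma)H}.
\]
Divide $I$ into $m$ equal intervals $I_j$ with left endpoints $s_j$, and let $\Delta_j=\int_{I_j}\varphi(X_t)\,dt$. Then
\[
\sum_j|\E_{s_j}\Delta_j|\le C\Lambda\,m\,\rho^{d+\gamma}(\rho/m)^{1-(d+\gamma)H}\le C\Lambda\,m\,\rho^{\alpha+\gamma(1-H)}.
\]
The variables $\Delta_j-\E_{s_j}\Delta_j$ are martingale differences. By Burkholder's inequality,
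\[
\Big\|\sum_j\Delta_j\Big\|_q\le C\Big\|\Big(\sum_j\Delta_j^2\Big)^{1/2}\Big\|_q+C\,m\,\rho^{\alpha+\gamma(1-H)}.
\]
Lemma \ref{mass} gives
\[
\Big\|\sum_j|\Delta_j|\Big\|_q\le C\rho^\alpha,\qquad
\Big\|\max_j|\Delta_j|\Big\|_q\le C\,m^{1/q}(\rho/m)^{1-dH}\rho^d\le C\rho^\alpha m^{-(1-dH)/2}.
\]
Since $\sum_j\Delta_j^2\le\max_j|\Delta_j|\sum_j|\Delta_j|$, the square function has norm at most $C\rho^\alpha m^{-(1-dH)/4}$. Taking $m=\lceil\rho^{-\gamma(1-H)/2}\rceil$ proves the lemma with $\kappa_0=\gamma(1-H)(1-dH)/8$.
\end{proof}

Dyadic intervals and cubes are taken half-open.

\begin{theorem}\label{boxes}
There is $\kappa_1>0$ such that the following holds almost surely, for every $\eps>0$ and all sufficiently small dyadic $\rho$. If $I\subset[\frac12,1]$ is a dyadic interval of length $\rho$, and $J,J'$ are dyadic cubes of side $\rho$ with a common face, then
\begin{equation}\label{boxest}
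\mu(I\times J)\le\rho^{\alpha-\eps},\qquad |\mu(I\times J)-\mu(I\times J')|\le\rho^{\alpha+\kappa_1}.
\end{equation}
\end{theorem}

\begin{proof}
Take $\kappa_1=\kappa_0/2$. Since $X$ is bounded, it suffices to consider cubes inside $[-1/\rho,1/\rho]^d$. There are then at most $C\rho^{-2d-1}$ triples $(I,J,J')$. By Lemmas \ref{mass} and \ref{shift}, each triple violates \eqref{boxest} with probability at most $C_q(\rho^{q\eps}+\rho^{q\kappa_1})$. Choose $q$ large and apply the Borel--Cantelli lemma, for each rational $\eps$.
\end{proof}

\subsection{Peaks of the occupation measure when $dH>1$}
In this subsection $dH>1$. For a number $\delta>0$ to be chosen, put
\[
\tau_k=(4/5)^k,\qquad r_k=\delta\,\tau_k^H .
\]
Let $W$ be a two-sided fractional Brownian motion in $\R^d$, and let $K\ge1$. We call $k\ge1$ \emph{favourable} if
\begin{equation}\label{fav}
\sup_{|u|\le\tau_k}|W_u|\le \frac{r_k}K
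\quad\text{and}\quad
\big|\{u:\tau_{k-1}<|u|\le1,\ |W_u|\le Kr_k\}\big|\le\frac{\tau_k}2 .
\end{equation}

\begin{lemma}\label{favlemma}
There are $\delta,\beta,c>0$, depending only on $d,H,K$, such that for every $n$, with probability at least $1-2e^{-cn}$, at least $\beta n$ of the integers $1,\dots,n$ are favourable.
\end{lemma}

\begin{proof}
Let $\xi_k$ be the indicator of the first event in \eqref{fav}, and let $\Xi=\sum_{k\le n}\xi_k$.

\emph{Step 1: returns.} Put $\mathcal G_j=\sigma(W_u:|u|\le\tau_j)$ and $\sigma=(4/5)^{(dH-1)/3}<1$. For $1\le j<k$ let
\[
T_{j,k}=\big|\{u:\tau_j<|u|\le\tau_{j-1},\ |W_u|\le Kr_k\}\big|,\qquad
A_{j,k}=\big\{T_{j,k}>\tfrac12(1-\sigma)\,\sigma^{k-j}\tau_k\big\}.
\]
If no $A_{j,k}$ with $j<k$ occurs, the second condition in \eqref{fav} holds. So the number of favourable $k\le n$ is at least
\[
\Xi-\sum_{j=1}^{n-1}Y_j,\qquad\text{where } Y_j=\sum_{j<k\le n}\xi_k\1_{A_{j,k}} .
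\]
By \eqref{lnd}, for $|u|>\tau_j$ the conditional density of $W_u$ given $\mathcal G_{j+1}$ is at most $C\tau_j^{-dH}$. Therefore
\[
\E[T_{j,k}\mid\mathcal G_{j+1}]\le C\tau_j^{1-dH}r_k^d=C\delta^d\sigma^{3(k-j)}\tau_k,\qquad
\PP(A_{j,k}\mid\mathcal G_{j+1})\le C\delta^d\sigma^{2(k-j)},
\]
with $C$ independent of $\delta$.

Let $\theta=\log(1/\sigma)$. If $Y_j>0$, then $Y_j\le k-j$ for the largest $k$ that contributes to it. Hence $e^{\theta Y_j}\le1+\sum_k\xi_k\1_{A_{j,k}}\sigma^{-(k-j)}$. As $\xi_k$ is $\mathcal G_{j+1}$-measurable for $k>j$, we obtain
\[
\E[e^{\theta Y_j-U_j}\mid\mathcal G_{j+1}]\le1,\qquad\text{where } U_j=C\delta^d\sum_{j<k\le n}\xi_k\,\sigma^{k-j}.
\]
The variable $\theta Y_j-U_j$ is $\mathcal G_{j-1}$-measurable. Conditioning successively, starting from the smallest $j$, we see that $\E\exp\sum_j(\theta Y_j-U_j)\le1$ when the sum is restricted to one parity of $j$. By the Cauchy--Schwarz inequality, $\E\exp\frac12\sum_j(\theta Y_j-U_j)\le1$ for the full sum. Now fix $\delta$ so small that $\sum_jU_j\le\theta\,\Xi/2$. Then
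\begin{equation}\label{ret}
\PP\Big(\sum_jY_j\ge\tfrac12\Xi+y\Big)\le e^{-\theta y/2},\qquad y>0.
\end{equation}

\emph{Step 2: a lower bound for $\Xi$.} Put $S_k=\tau_k^{-H}\sup_{|u|\le\tau_k}|W_u|$ and
\[
G(W)=\sum_{k=1}^n(1-KS_k/\delta)_+\le\Xi .
\]
All the $S_k$ have the same law, which charges every neighbourhood of $0$. Thus $\E G(W)=8\beta n$ for some $\beta>0$.

Let $h$ be in the Cameron--Martin space. For suitable $|u_k|\le\tau_k$ and unit vectors $e_k$,
\[
|G(W+h)-G(W)|\le\frac K\delta\sum_k\tau_k^{-H}\langle e_k,h_{u_k}\rangle
\le\frac K\delta\,\|h\|\,\Big\|\sum_k\tau_k^{-H}\langle e_k,W_{u_k}\rangle\Big\|_2 .
\]
For $k\ge l$ we have $|R(u_k,u_l)|\le\tau_k^{2H}$ if $H\le\frac12$, and $|R(u_k,u_l)|\le C\tau_k\tau_l^{2H-1}$ if $H>\frac12$. In both cases
\[
(\tau_k\tau_l)^{-H}|R(u_k,u_l)|\le C\,(4/5)^{(k-l)\min\{H,1-H\}} .
\]
So the last $L^2$ norm is at most $C\sqrt n$, and \eqref{conc} gives $\PP(\Xi<4\beta n)\le e^{-cn}$. Together with \eqref{ret} for $y=\beta n$, this proves the lemma.
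\end{proof}

Given a finite measure $\mu$ on a Euclidean space, we call $x$ an \emph{$r$-peak} of $\mu$ if
\begin{equation}\label{peak}
\mu(\ball(x,r))>\tfrac12\,\mu(\ball(x,200r)).
\end{equation}
We write $N_n(x)$ for the number of $k\in\{1,\dots,n\}$ such that $x$ is an $r_k$-peak.

\begin{theorem}\label{peaks}
Let $\mathbf X_t$ be either $X_t$ or $(t,X_t)$, and let $\mu$ be the image of Lebesgue measure on $[0,1]$ under $\mathbf X$. There are deterministic $\delta,\beta_1,c_1>0$ such that, almost surely, for every $a\in(0,\frac12)$ and all large $n$,
\[
\big|\{t\in[a,1-a]:N_n(\mathbf X_t)<\beta_1n\}\big|\le e^{-c_1n}.
\]
\end{theorem}

\begin{proof}
Let $C_V\ge1$ bound the norms of $V$ and $V^{-1}$. Take $K=201C_V$, and let $\delta,\beta$ be given by Lemma \ref{favlemma}. Put $n'=\lfloor\kappa n\rfloor$, with $\kappa$ as in Proposition \ref{euler}. For $t\in[a,1-a]$ and $\tau_n\le a$, let $\mathcal E_n(t)$ be the event that at least $\beta n'/2$ integers $k\in(n,n+n']$ satisfy
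\begin{align}
&\sup_{|s-t|\le\tau_k}|B_s-B_t|\le r_k/K,\label{e1}\\
&\big|\{s:\tau_{k-1}<|s-t|\le\tau_n,\ |B_s-B_t|\le Kr_k\}\big|\le\tau_k/2,\label{e2}\\
&\big|\{s\in[0,1]:|s-t|>\tau_n,\ |X_s-X_t|\le200r_k\}\big|\le\tau_k/2.\label{e3}
\end{align}
Apply Lemma \ref{favlemma} to $W_u=\tau_n^{-H}(B_{t+\tau_nu}-B_t)$. Outside an event of probability $2e^{-cn'}$, at least $\beta n'$ of these integers satisfy \eqref{e1} and \eqref{e2}.

For \eqref{e3}, we condition at time $\max\{\min\{s,t\},a/2\}$ and use Theorem \ref{density}. This gives
\begin{equation}\label{twopoint}
\PP(|X_s-X_t|\le r)\le C_a\,r^d|s-t|^{-dH},\qquad s\in[0,1],\ t\in[a,1-a].
\end{equation}
The left side of \eqref{e3} therefore has expectation at most
\[
C_a\,r_k^d\,\tau_n^{1-dH}\le C_a\,\tau_k\,(4/5)^{(k-n)(dH-1)} .
\]
By Markov's inequality, \eqref{e3} holds for all $k>n+\beta n'/2$ outside an event of probability $C_a(4/5)^{(dH-1)\beta n'/2}$. Hence $\PP(\mathcal E_n(t)^c)\le C_ae^{-2c_2n}$, where $c_2>0$ does not depend on $a$. Fubini's theorem and the Borel--Cantelli lemma show that, almost surely, for all large $n$,
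\[
\big|\{t\in[a,1-a]:\mathcal E_n(t)\text{ fails}\}\big|\le e^{-c_2n}.
\]

We now argue pathwise. Since $H<1$, we have $\tau_n^{H+\kappa}=o(r_{n+n'})$. By Proposition \ref{euler}, for all large $n$, all $k\in(n,n+n']$ and all $|s-t|\le\tau_n$,
\[
|X_s-X_t-V(X_t)(B_s-B_t)|\le r_k/4,\qquad \tau_k\le r_k/4 .
\]
Suppose that $k$ satisfies \eqref{e1}--\eqref{e3}. Then \eqref{e1} gives $\mu(\ball(\mathbf X_t,r_k))\ge2\tau_k$. If $|s-t|\le\tau_n$ and $|X_s-X_t|\le200r_k$, then $|B_s-B_t|\le Kr_k$. So \eqref{e2} and \eqref{e3} give
\[
\mu(\ball(\mathbf X_t,200r_k))\le2\tau_{k-1}+\tau_k=\tfrac72\tau_k .
\]
Thus $\mathbf X_t$ is an $r_k$-peak, and $N_{2n}(\mathbf X_t)\ge\beta n'/2$ on $\mathcal E_n(t)$. As $N_n$ is nondecreasing in $n$, the theorem follows with $\beta_1=\beta\kappa/8$ and $c_1=c_2/4$, on taking $a$ rational.
\end{proof}

\section{Conformal dimension of the graph and the range}

We recall three standard facts (see \cite{MT}). Conformal dimension is monotone under inclusion. It is at least the topological dimension. Finally, the mass distribution principle states that $\dimH M\ge p$ whenever $M$ carries a probability measure giving mass at most $C(\diam A)^p$ to every small Borel set $A$.

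\subsection{Minimality when $dH<1$}
The following criterion allows $N$ time parameters, at no extra cost. Its second step is the length--volume argument of \cite{Pa,Ty,BT}.

\begin{proposition}\label{critmin}
Let $N>dH$ and $\alpha=N+(1-H)d$. Let $T\subset\R^N$ be a closed dyadic cube, and let $g:T\to\R^d$ be $\gamma$-H\"older for every $\gamma<H$. Put $\mu(I\times J)=|I\cap g^{-1}(J)|$. Suppose that there is $\kappa_1>0$ such that, for every $\eps>0$ and all small dyadic $\rho$, the bounds \eqref{boxest} hold for all dyadic cubes $I\subset T$ and $J,J'\subset\R^d$ of side $\rho$, with $J,J'$ sharing a face. Then the graph $E$ of $g$ satisfies $\dimC E=\dimH E=\alpha$, and $g(T)$ has nonempty interior.
\end{proposition}

\begin{proof}
A \emph{box} will mean a dyadic cube $I\times J$ of $\R^{N+d}$. By H\"older continuity, at most $C_\eps\rho^{-\alpha-d\eps}$ boxes of side $\rho$ meet $E$. Hence $\dimH E\le\alpha$.

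Let $f:E\to(M,\dd)$ be quasisymmetric, and put
\[
\omega(x,r)=\sup\{\dd(f(x),f(y)):y\in E\cap\ball(x,r)\}.
\]
For distinct $x,y\in E$,
\begin{equation}\label{om1}
\dd(f(x),f(y))\le\omega(x,|x-y|)\le\eta(1)\,\dd(f(x),f(y)).
\end{equation}
Since $E$ is connected, either $E\subset\ball(x,r)$ or some point of $E$ is at distance exactly $r$ from $x$. In both cases $\omega(x,2r)\le\eta(2)\,\omega(x,r)$. Iterating and using the triangle inequality, we find $C,\ell>0$ such that
\begin{equation}\label{om2}
\omega(x',Lr)\le CL^\ell\,\omega(x,r)\qquad\text{if } L\ge1,\ x,x'\in E,\ |x-x'|\le Lr .
\end{equation}

Fix $p$ with $\max\{1,\alpha-1\}\le p<\alpha$. We shall prove $\dimH f(E)\ge p$. Put $\sigma=(\alpha-p)/4$, and choose $\theta\in(0,1)$ such that
\[
3\theta<\kappa_1,\qquad (1+2\theta)H<1,\qquad \theta\ell p\le\sigma .
\]
Put $\zeta=\sigma\theta/4$ and $\eps=\theta\zeta/(4(d+1))$. Starting from a sufficiently small dyadic $\rho_0$, choose dyadic numbers $\rho_k$ with $\rho_k^{1+2\theta}\le\rho_{k+1}\le\rho_k^{1+\theta}$. We call a box of side $\rho_k$ \emph{heavy} if its mass is at least $\rho_k^{\alpha+\zeta}$. Since $d\eps<\zeta$, the box count above shows that there is a heavy box $Q_0$ of side $\rho_0$.

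\emph{Step 1: heavy rows.} Let $Q=I\times J$ be a heavy box of side $\rho=\rho_k$, and write $\rho'=\rho_{k+1}$ and $L=\rho/\rho'$. A \emph{row} of $Q$ is a set $I'\times J$, where $I'\subset I$ is a dyadic cube of side $\rho'$. It consists of $L^d$ boxes of side $\rho'$. We claim that $Q$ has at least $L^{\alpha-d-\sigma}$ rows in which every box is heavy.

If the row $I'\times J$ has positive mass, then $g(I')$ lies within distance $C(\rho')^{H-\eps}$ of $J$. As $\rho\le(\rho')^H$, this neighbourhood of $J$ is covered by $C((\rho')^{H-\eps}/\rho)^d$ dyadic cubes of side $\rho$. By the first bound in \eqref{boxest}, the number of rows of positive mass is at most
\[
C\,(\rho')^{-N}\big((\rho')^{H-\eps}/\rho\big)^d\rho^{\alpha-\eps}.
\]
So $Q$ contains at most $C\rho^\alpha(\rho')^{-\alpha-(d+1)\eps}$ boxes of side $\rho'$ with positive mass. Those of mass less than $2(\rho')^{\alpha+\zeta}$ have total mass at most
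\[
C\rho^\alpha(\rho')^{\zeta(1-\theta/4)}\le C\rho^{\alpha+\zeta(1+\theta/2)}\le\tfrac12\rho^{\alpha+\zeta}.
\]
Again by \eqref{boxest}, the number of boxes of mass at least $2(\rho')^{\alpha+\zeta}$ is therefore at least
\[
\tfrac12\rho^{\alpha+\zeta}(\rho')^{\eps-\alpha}\ge\tfrac12L^\alpha\rho^{2\zeta}\ge\tfrac12L^{\alpha-\sigma/2}\ge L^{\alpha-\sigma}.
\]
These boxes occupy at least $L^{\alpha-d-\sigma}$ rows. Within a row, any two boxes are joined by at most $dL$ steps across faces, and $L\le(\rho')^{-2\theta}$. By the second bound in \eqref{boxest}, every box in one of these rows has mass at least
\[
2(\rho')^{\alpha+\zeta}-d\,(\rho')^{\alpha+\kappa_1-2\theta}\ge(\rho')^{\alpha+\zeta}.
\]
This proves the claim.

We call the boxes in these rows the \emph{children} of $Q$. The descendants of $Q_0$ form a tree. In each generation, their projections to $\R^d$ cover the projection of $Q_0$, and each projection meets $g(T)$. Since $g(T)$ is closed, it contains the projection of $Q_0$.

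\emph{Step 2: one generation in the image.} For each box $Q$ of the tree, choose $x_Q\in Q\cap E$, and put $\omega_Q=\omega(x_Q,\rho)$, where $\rho$ is the side of $Q$. Each row of children splits into $L^{d-1}$ chains $Q_1,\dots,Q_L$ of consecutive boxes, parallel to the first axis of $\R^d$. In such a chain,
\[
|x_{Q_i}-x_{Q_{i+1}}|\le C\rho',\qquad |x_{Q_1}-x_{Q_L}|\ge\rho/2 .
\]
By \eqref{om1} and \eqref{om2},
\[
\omega_Q\le C\,\dd(f(x_{Q_1}),f(x_{Q_L}))\le C\sum_{i=1}^L\omega_{Q_i}\le CL^{1-1/p}\Big(\sum_{i=1}^L\omega_{Q_i}^p\Big)^{1/p}.
\]
There are at least $L^{\alpha-1-\sigma}$ chains. Summing over them, we get
\begin{equation}\label{gain}
\sum_{Q'\text{ child of }Q}\omega_{Q'}^p\ge cL^{\alpha-p-\sigma}\omega_Q^p=cL^{3\sigma}\omega_Q^p\ge L^{2\sigma}\omega_Q^p .
\end{equation}

\emph{Step 3: mass distribution.} Give $Q_0$ weight $1$, and share the weight of each box among its children in proportion to $\omega_{Q'}^p$. By \eqref{gain}, a box $Q$ of generation $k$ has weight at most $C\rho_k^{2\sigma}\omega_Q^p$. The weights define a probability measure on the infinite branches of the tree. Let $\nu$ be its image on $E$ under the map that sends a branch to its limit point. The bound on the weights shows that $\nu$ has no atoms.

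Let $A\subset E$ be a Borel set with $\rho_{k+1}\le\diam A<\rho_k$, and put $L=\rho_k/\rho_{k+1}\le\rho_k^{-2\theta}$. The set $A$ meets the closures of at most $3^{N+d}$ boxes $Q$ of generation $k$. For each of them, \eqref{om1} and \eqref{om2} give $\omega_Q\le CL^\ell\diam f(A)$. Therefore
\[
\nu(A)\le C\rho_k^{2\sigma-2\theta\ell p}\,(\diam f(A))^p\le C\,(\diam f(A))^p .
\]
Since $f^{-1}$ is uniformly continuous, the mass distribution principle yields $\dimH f(E)\ge p$. Letting $p\uparrow\alpha$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part i]
By Proposition \ref{euler} and Theorem \ref{boxes}, we may almost surely apply Proposition \ref{critmin} to the restriction of $X$ to $T=[\frac12,1]$. By monotonicity, $\dimC\Gr X\ge1+(1-H)d$. H\"older continuity on $[0,1]$ gives $\dimH\Gr X\le1+(1-H)d$. The range has nonempty interior, so its conformal dimension is $d$.
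\end{proof}

\begin{remark}
Proposition \ref{critmin} also applies to fractional Brownian fields from $\R^N$ to $\R^d$ with $N>dH$. For a cube $I$ of side $\rho$ away from the origin and for small $\gamma>0$, their local times satisfy \cite[Section 2]{Xi}
\[
\|L(y,I)\|_q\le C_q\,\rho^{N-dH},\qquad \|L(y,I)-L(y',I)\|_q\le C_q\,|y-y'|^\gamma\rho^{N-(d+\gamma)H}.
\]
Integrating in $y$ gives the analogues of Lemmas \ref{mass} and \ref{shift}, and hence \eqref{boxest}. Their graphs over $[0,1]^N$ are therefore almost surely minimal, with conformal dimension $N+(1-H)d$.
\end{remark}

\subsection{Failure of minimality when $dH>1$}
We now turn peaks into a change of metric. The construction of quasisymmetric metrics from multiplicative weights goes back to \cite{DS} (see also \cite{CP}), and contraction at a positive proportion of scales is the mechanism of \cite{RS}. Because our sets are connected, every contraction has to be compensated on a surrounding annulus. At a peak, that annulus carries little mass.

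\begin{proposition}\label{critdrop}
Let $\alpha,\beta,c,\delta>0$, $\lambda\in(0,1)$ and $r_k=\delta\lambda^k$. There is $\alpha'<\alpha$, depending only on $\alpha,\beta,c,\lambda$, with the following property. Let $\mu$ be a finite measure with compact support in $\R^m$, and let $N_n$ count its $r_k$-peaks for $1\le k\le n$. Then there is a metric $\dd$ on $\R^m$ such that the identity map onto $(\R^m,\dd)$ is quasisymmetric, and
\[
\dimH(\supp\nu,\dd)\le\alpha'
\]
for every measure $\nu\le\mu$ that satisfies both of the following conditions.
\begin{itemize}
\item[(1)] For every $\zeta>0$ there is $c_\zeta>0$ such that $\nu(\ball(x,r))\ge c_\zeta r^{\alpha+\zeta}$ for all $x\in\supp\nu$ and $r\le1$.
\item[(2)] $\nu\{N_n<\beta n\}\le e^{-cn}$ for all large $n$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $\Sigma=(1-\lambda)^{-1}$. Choose $\eps>0$ so small that, with $\theta=\alpha\eps$,
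\[
e^\eps\le\lambda^{-1/2},\qquad 32\,\eps\Sigma\le\lambda,\qquad 344\,\theta\Sigma\le\log2,\qquad \theta\le c/2 .
\]

\emph{Step 1: contractions.} Two $r$-peaks $x,y$ cannot satisfy $2r<|x-y|\le199r$. Indeed, $\ball(y,r)$ would lie in $\ball(x,200r)\setminus\ball(x,r)$, so \eqref{peak} would give $\mu(\ball(y,r))<\mu(\ball(x,r))$, and the reverse inequality would follow by symmetry. For $k\ge1$, let $\mathcal Z_k$ be a maximal set of $r_k$-peaks at mutual distances greater than $2r_k$. It is finite, its points are more than $199r_k$ apart, and every $r_k$-peak is within $2r_k$ of it. For $k\le0$, let $\mathcal Z_k$ be empty.

Put $h(v)=\min\{v,(84-v)_+/20\}$, and define
\[
\psi_k(x)=x-\eps r_k\sum_{z\in\mathcal Z_k}h\Big(\frac{|x-z|}{r_k}\Big)\frac{x-z}{|x-z|},
\]
where a term is $0$ if $x=z$. This map moves points by at most $4\eps r_k$ and is $(1+\eps/20)$-Lipschitz. It is a homothety of ratio $1-\eps$ on each $\ball(z,4r_k)$, and it is the identity outside the balls $\ball(z,84r_k)$.

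Let $\phi$ be the continuous function equal to $-1$ on $[0,2]$, to $\frac1{20}$ on $[3,85]$ and to $0$ on $[86,\infty]$, and affine on the two remaining intervals. Put $\phi_k(x)=\phi(\operatorname{dist}(x,\mathcal Z_k)/r_k)$. Considering separately the cases where this distance is at most $3r_k$, between $3r_k$ and $85r_k$, or larger, we see that
\begin{equation}\label{lip}
\psi_k\text{ is }e^{\eps\phi_k(x)}\text{-Lipschitz on }\ball(x,r_k),\qquad x\in\R^m .
\end{equation}
For $k\in\mathbb Z$ define
\[
w_k(x)=\exp\Big(\eps\sum_{j\le k}\phi_j(x)\Big),\qquad \omega_k(x)=r_kw_k(x).
\]
We have $|\phi_j|\le1$, the function $\phi_j$ is $2/r_j$-Lipschitz, and $\sum_{j\le k}1/r_j=\Sigma/r_k$. Hence
\begin{equation}\label{harnack}
\lambda^{3/2}\le\frac{\omega_{k+1}(x)}{\omega_k(x)}\le\lambda^{1/2},\qquad
w_k(y)\le2w_k(x)\quad\text{if }|x-y|\le2r_k .
\end{equation}

\emph{Step 2: the metric.} Since $e^\eps\lambda<1$, the limit $\Psi_k=\lim_{n}\psi_{k+1}\circ\cdots\circ\psi_n$ exists. It satisfies
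\[
\Psi_{k-1}=\psi_k\circ\Psi_k,\qquad |\Psi_k(x)-x|\le4\eps\Sigma r_k\le\lambda r_k/8 .
\]
For $x\ne y$, let $n=n(x,y)$ be the integer with $r_{n+1}/2<|x-y|\le r_n/2$. Then
\[
\lambda r_n/4\le|\Psi_n(x)-\Psi_n(y)|\le r_n,
\]
and $\Psi_j(x),\Psi_j(y)\in\ball(x,r_j)$ for all $j\le n$. Applying \eqref{lip} repeatedly, we get
\begin{equation}\label{comp}
w_k(x)\,|\Psi_k(x)-\Psi_k(y)|\le\omega_n(x),\qquad k\le n .
\end{equation}
Now define
\[
g_{k,z}(x)=w_k(z)\big(r_k-|\Psi_k(x)-\Psi_k(z)|\big)_+,\qquad
\dd(x,y)=\sup_{k\in\mathbb Z,\ z\in\R^m}|g_{k,z}(x)-g_{k,z}(y)| .
\]
We claim that
\begin{equation}\label{metric}
\tfrac14\lambda\,\omega_n(x)\le\dd(x,y)\le4\,\omega_n(x),\qquad n=n(x,y).
\end{equation}
The lower bound follows on taking $k=n$ and $z=x$. For the upper bound, suppose that $g_{k,z}(x)>g_{k,z}(y)$. Then $|x-z|\le2r_k$, so $w_k(z)\le2w_k(x)$. If $k\le n$, then $g_{k,z}(x)-g_{k,z}(y)\le2\omega_n(x)$ by \eqref{comp}. If $k>n$, this difference is at most $g_{k,z}(x)\le2\omega_k(x)\le2\omega_n(x)$. When $g_{k,z}(y)>g_{k,z}(x)$, we exchange $x$ and $y$ and use $\omega_n(y)\le2\omega_n(x)$. This proves \eqref{metric}.

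The triangle inequality for $\dd$ is clear, so $\dd$ is a metric. By \eqref{harnack} and \eqref{metric}, the identity map is quasisymmetric, with $\eta(t)=C\max\{t^{1/2},t^{3/2}\}$.

\emph{Step 3: the weights are small on average.} Put $\tilde\phi_k=\phi_k^+-\frac12\phi_k^-$ and $M_n=\exp(\theta\sum_{k\le n}\tilde\phi_k)$. We first show that
\begin{equation}\label{super}
\int M_n\,d\mu\le\int M_{n-1}\,d\mu .
\end{equation}
The two integrands agree outside the disjoint balls $\ball(z,86r_n)$, $z\in\mathcal Z_n$. On such a ball, $\log M_{n-1}$ oscillates by at most $344\,\theta\Sigma\le\log2$. Moreover $\tilde\phi_n=-\frac12$ on $\ball(z,r_n)$, and $\tilde\phi_n\le\frac1{20}$ on the rest of the ball, which has smaller mass by \eqref{peak}. Writing $b$ for the minimum of $M_{n-1}$ on the ball, we obtain
\[
\int_{\ball(z,86r_n)}(M_n-M_{n-1})\,d\mu\le b\,\big[2(e^{\theta/20}-1)-(1-e^{-\theta/2})\big]\,\mu(\ball(z,r_n))\le0,
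\]
because $\theta\le1$. This proves \eqref{super}.

At every $r_k$-peak we have $\phi_k=-1$. Hence $w_n^\alpha\le M_ne^{-\theta N_n/2}$, and we also have $w_n^\alpha\le e^{\theta n}$. Let $c'=\min\{\theta\beta,c\}/2$. By \eqref{super} and condition (2), for large $n$,
\begin{equation}\label{avg}
\int w_n^\alpha\,d\nu\le e^{-\theta\beta n/2}\mu(\R^m)+e^{\theta n}e^{-cn}\le Ce^{-c'n}.
\end{equation}

\emph{Step 4: covering.} Let $(x_i)$ be a maximal subset of $\supp\nu$ with mutual distances greater than $r_n/4$. The balls $\ball(x_i,r_n/4)$ cover $\supp\nu$, and by \eqref{metric} their $\dd$-diameters are at most $8\omega_n(x_i)\le8\delta\lambda^{n/2}$. The balls $\ball(x_i,r_n/8)$ are disjoint. So condition (1), \eqref{harnack} and \eqref{avg} give
\[
\sum_i\omega_n(x_i)^\alpha\le Cr_n^{-\zeta}\int w_n^\alpha\,d\nu\le C\lambda^{-\zeta n}e^{-c'n}.
\]
Since $\omega_n\ge\delta\lambda^{3n/2}$, it follows that
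\[
\sum_i\omega_n(x_i)^{\alpha-\zeta}\le C\lambda^{-5\zeta n/2}e^{-c'n}.
\]
Choose $\zeta\in(0,\alpha)$ with $\lambda^{-5\zeta/2}<e^{c'}$. The right side then tends to $0$, and the proposition holds with $\alpha'=\alpha-\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part ii]
Let $\mathbf X$ and $\mu$ be as in Theorem \ref{peaks}. H\"older continuity gives $\dimH\mathbf X([0,1])\le1/H$. By \eqref{twopoint}, for $0<\gamma<1/H<d$ and $s,t\in[\frac14,\frac34]$ we have $\E|X_s-X_t|^{-\gamma}\le C|s-t|^{-\gamma H}$. Frostman's theorem then gives the reverse inequality, as in \cite{LO}.

Apply Proposition \ref{critdrop} to $\mu$, with $\alpha=1/H$, $\lambda=(4/5)^H$ and the constants $\delta,\beta_1,c_1$ of Theorem \ref{peaks}. This yields a deterministic $\alpha'<1/H$ and a metric $\dd$. For $a\in(0,\frac12)$, let $\nu_a\le\mu$ be the image of Lebesgue measure on $[a,1-a]$ under $\mathbf X$. Almost surely, every $\nu_a$ satisfies condition (1) by H\"older continuity, and condition (2) by Theorem \ref{peaks}. Hence $\mathbf X([a,1-a])$ has dimension at most $\alpha'$ in the metric $\dd$, which does not depend on $a$. Letting $a\downarrow0$ along a sequence, we conclude that
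\[
\dimC\mathbf X([0,1])\le\dimH\big(\mathbf X([0,1]),\dd\big)\le\alpha'<\frac1H .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{BNOT} F. Baudoin, E. Nualart, C. Ouyang and S. Tindel, On probability laws of solutions to differential systems driven by a fractional Brownian motion, \emph{Ann. Probab.} 44 (2016), 2554--2590.

\bibitem{BHL} I. Binder, H. Hakobyan and W.-B. Li, Conformal dimension of the Brownian graph, \emph{Duke Math. J.} 174 (2025).

\bibitem{BT} C. J. Bishop and J. T. Tyson, Locally minimal sets for conformal dimension, \emph{Ann. Acad. Sci. Fenn. Math.} 26 (2001), 361--373.

\bibitem{Bo} V. I. Bogachev, \emph{Gaussian Measures}, Amer. Math. Soc., 1998.

\bibitem{CP} M. Carrasco Piaggio, On the conformal gauge of a compact metric space, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 46 (2013), 495--548.

\bibitem{CD} R. Catellier and R. Duboscq, Regularization by noise for rough differential equations driven by Gaussian rough paths, \emph{Ann. Probab.} 53 (2025).

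\bibitem{DS} G. David and S. Semmes, Strong $A_\infty$ weights, Sobolev inequalities and quasiconformal mappings, in \emph{Analysis and Partial Differential Equations}, Dekker, 1990, 101--111.

\bibitem{DM} C. Doherty and J. Miller, On the Sobolev removability of the graph of one-dimensional Brownian motion, arXiv:2312.07270.

\bibitem{FV} P. K. Friz and N. B. Victoir, \emph{Multidimensional Stochastic Processes as Rough Paths}, Cambridge Univ. Press, 2010.

\bibitem{Le} K. L\^e, A stochastic sewing lemma and applications, \emph{Electron. J. Probab.} 25 (2020), no. 38.

\bibitem{Liu} H. Liu, Conformal non-removability of the Brownian graph, arXiv:2610.00798.

\bibitem{LO} S. Lou and C. Ouyang, Fractal dimensions of rough differential equations driven by fractional Brownian motions, \emph{Stochastic Process. Appl.} 126 (2016), 2410--2429. Statement numbers refer to the arXiv version of January 2015.

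\bibitem{MT} J. M. Mackay and J. T. Tyson, \emph{Conformal Dimension: Theory and Application}, Amer. Math. Soc., 2010.

\bibitem{MiT} J. Miller and Y. Tian, The conformal dimension of the Brownian sphere is two, arXiv:2603.24473.

\bibitem{Pa} P. Pansu, Dimension conforme et sph\`ere \`a l'infini des vari\'et\'es \`a courbure n\'egative, \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} 14 (1989), 177--212.

\bibitem{Pi} L. D. Pitt, Local times for Gaussian vector fields, \emph{Indiana Univ. Math. J.} 27 (1978), 309--330.

\bibitem{RS} E. Rossi and V. Suomala, Fractal percolation and quasisymmetric mappings, \emph{Int. Math. Res. Not.} (2021).

\bibitem{Ty} J. T. Tyson, Sets of minimal Hausdorff dimension for quasiconformal maps, \emph{Proc. Amer. Math. Soc.} 128 (2000), 3361--3367.

\bibitem{Xi} Y. Xiao, H\"older conditions for the local times and the Hausdorff measure of the level sets of Gaussian random fields, \emph{Probab. Theory Related Fields} 109 (1997), 129--157.

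\end{thebibliography}

\end{document}
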